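# A polynomial-time algorithm for Alexandrov's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Alexandrov's theorem, a sphere glued from Euclidean triangles, with total angle at most $2\pi$ at every point, is the boundary of a unique convex polyhedron. We approximate the vertices of this polyhedron in time polynomial in the number of triangles and in the logarithms of the accuracy and of the geometric parameters. The best previous algorithm, due to Kane, Price and Demaine, is pseudopolynomial. The analysis resembles that of Li, Liu and Tang for the Minkowski problem: every iterate solves a perturbed problem exactly, and a priori estimates for that problem control the whole iteration.

## 1. Introduction

Glue finitely many Euclidean triangles along sides of equal length to form a sphere $M$, with total angle at most $2\pi$ at every point. A point with angle $2\pi-\delta_i<2\pi$ is a *vertex*, and $\delta_i$ is its *curvature*. Alexandrov [1] proved that $M$ is the boundary of a convex polyhedron $P\subset\mathbb R^3$, possibly a doubly covered polygon, and that $P$ is unique up to isometry. His proof does not construct $P$.

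**Previous results.** Demaine and O'Rourke [6, Open Problem 23.22] ask for a polynomial-time algorithm or a numerical procedure that finds $P$.

- Volkov [14] gave a variational existence proof. Bobenko and Izmestiev [4] gave a constructive proof and a numerical procedure, without a time bound.
- Sabitov's algebraic method takes exponential time; see [10, §1].
- O'Rourke [13] solved the case of a flat $P$ in polynomial time.
- Kane, Price and Demaine [10] compute an approximately isometric, approximately convex embedding in time
$$\widetilde O\big(n^{915/2}S^{832}\,\varepsilon^{-121}\,\varepsilon_1^{-445}\,\varepsilon_8^{-617}\big).$$
Here $n$ counts vertices, $S$ is a ratio of largest to smallest lengths, $\varepsilon$ is an accuracy parameter, and the curvatures lie in $[\varepsilon_1,2\pi-\varepsilon_8]$.

The last bound is exponential in the number of digits of both input and output. Its authors write that "the polynomial-time challenge remains open (and perhaps unlikely)". It is the best general bound I know, and it is still the one quoted in 2026 [9].

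**Theorem 1.** Let $M$ be given by the plane coordinates of $m$ triangles and their gluing. Let $R$ be the longest side divided by the smallest altitude, let $\delta$ be the smallest curvature of a vertex, and let $0<\varepsilon<1$. A deterministic algorithm computes points $x_i\in\mathbb R^3$ with
$$|x_i-p_i|\le\varepsilon\operatorname{diam}M,$$
where the $p_i$ are the corresponding vertices of a congruent copy of $P$.

(a) On a real RAM with $+,-,\times,\div,\sqrt{\ }$ and comparisons, the time is polynomial in $m$, $\log R$, $\log(2\pi/\delta)$ and $\log(1/\varepsilon)$.

(b) Suppose the coordinates are rational. Suppose also that the input lists the triangles crossed by a shortest path from one vertex of largest curvature to each other vertex. Then the time on a Turing machine is polynomial in the input length and $\log(1/\varepsilon)$.

No genericity is assumed, the edges of $P$ are not given, and $P$ may be flat. Part (b) shows that unit-cost real arithmetic is needed only to find shortest paths in an arbitrary gluing. For that step we use [8, 12], and we claim no bit-complexity bound for it. The main loop has $O(n^{11/2}\log(n/\xi))$ rounds to reach angular defect $\xi$, whatever the geometry of $M$.

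**Method and credit.** Li, Liu and Tang [11] analyse a scheme for the smooth Minkowski problem by treating each iterate as an exact solution with perturbed data. Three steps of our argument have parallels in theirs.

1. A priori estimates for the perturbed problem restore all geometric bounds at every iterate, so no constant drifts (§3).
2. The defect satisfies an exact recursion (§4).
3. A stationary estimate bounds the remaining error by the current defect (§5).

Our iterates are generalized polyhedra in the sense of [4, 14], and changing their radii monotonically is Volkov's idea. We choose which radii to change by looking for a gap in the sorted defects. This device comes from market equilibrium algorithms [3, 7].

As in [11], the linearized operator is a divergence term plus a zeroth-order term of unfavourable sign. The first only redistributes defect, while the second creates it. The main new point is that the created defect is exactly the increase of a solid angle, and that all future increase of this angle is at most $3n^2$ times the present defect. This gives geometric convergence with no bound on a Jacobian or Hessian.

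## 2. Preliminaries

Call the vertices $v,1,\dots,n$, and let $d$ be the distance on $M$. If $n=2$, then $P$ is the triangle with the three intrinsic distances as sides. So let $n\ge3$. The curvatures sum to $4\pi$, so the largest is at least $3\pi/n$. After choosing $v$ and scaling, we assume
$$\delta_v\ge 2\pi/n,\qquad \operatorname{diam}M\le1 .$$
Fix a lower bound $\lambda\in(0,1/n]$ for all curvatures and all distances between vertices. We write $C_\lambda$ for any quantity bounded by $\lambda^{-c}$ with $c$ an absolute constant. Put
$$L=2\pi-\delta_v,\qquad \gamma=\cos(L/4)\ge 1/n .$$

### Comparison geometry

We use the following standard facts; see [5, Part II] and [2, Ch. 9].

- **(C1)** In a CAT(1) space, local geodesics of length at most $\pi$ are shortest. Geodesics of length less than $\pi$ are unique and vary continuously with their endpoints.
- **(C2)** A compact, locally CAT(1) length space is CAT(1) unless it contains an isometrically embedded circle of length less than $2\pi$.
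- **(C3)** The Euclidean cone over a CAT(1) space is CAT(0), and its spherical suspension is CAT(1). Gluing two CAT(1) spaces along a geodesic of length less than $\pi$ gives a CAT(1) space.
- **(C4)** (Reshetnyak.) A closed polygon of length $l<2\pi$ in a CAT(1) space is majorized by a convex spherical polygon $\Omega$, possibly degenerate, with the same side lengths. That is, a 1-Lipschitz map of $\Omega$ sends $\partial\Omega$ onto the polygon, preserving arc length. The angles of $\Omega$ are at least those of the given polygon.

Such an $\Omega$ lies in the cap of radius $l/4$ about the midpoint of two points bisecting its perimeter. Hence its area is at most $2\pi(1-\cos(l/4))$.

### Piecewise quadratic functions

This material is from [4, §2]. Triangulations of $M$ are geodesic and have vertex set $\{v,1,\dots,n\}$. Edge lengths are written $\ell_{ij}$.

Given a triangulation $T$ and radii $r_i>0$, with $r_v=0$, let $q=q_{T,r}$ be the function with $q(i)=r_i^2$ that has the form $|x-a|^2+h^2$ on each triangle. Here $a$ is a point in the plane of the triangle, and $h^2$ is a real number. If $h^2>0$, the triangle is the base of a tetrahedron of height $h$ whose lateral edges are the three radii.

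The *crease* of an edge is minus the sum of the two normal derivatives of $q$ into the adjacent triangles. It is constant along the edge and affine in the $r_i^2$.

A continuous function $f$ is *2-concave* if $f(\sigma(s))-s^2$ is concave along every unit-speed geodesic $\sigma$ that avoids the vertices. Thus $q$ is 2-concave exactly when all creases are nonnegative. Since $M$ has nonnegative curvature, $d(v,\cdot)^2$ is 2-concave.

Suppose an edge with negative crease is the diagonal of a strictly convex quadrilateral formed by its two triangles. Flipping it raises $q$, strictly on the interior of the removed edge. The values of $q$ on an edge depend only on that edge and its two radii. Hence, **in a sequence of such flips with fixed radii, a removed edge never returns.**

**Lemma 2.** (a) If $f$ is 2-concave, then on each triangle of $T$ the function $f-q_{T,r}$ attains its minimum at a corner. In particular, two 2-concave functions $q_{T,r}$ and $q_{T',r'}$ differ by at most $\max_i|r_i^2-r_i'^2|$.

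(b) Let $q$ be 2-concave and positive away from $v$. Then $h^2\ge0$ on every triangle. If $h=0$ on a triangle, then $d(v,x)^2\le q(x)$ on it.

*Proof.* In (a) the difference is concave on the triangle. For (b), start at a generic point $x$ of the triangle and follow the geodesic in the direction of $a$. It meets no vertex before time $|x-a|$. By 2-concavity, $q\le(|x-a|-s)^2+h^2$ at time $s$. So $q\le h^2$ at its endpoint. If $h=0$, that endpoint is $v$. ∎

## 3. States and their a priori estimates

A *state* is a pair $(T,r)$ satisfying three conditions.

**(S1)** The edges at $v$ end at distinct vertices other than $v$, and $r_i=\ell_{vi}$ for each of these. The triangles not containing $v$ form a closed disc $B$.

We call the neighbours of $v$ *boundary* vertices and the other vertices of $B$ *interior*.

**(S2)** Every triangle of $B$ has $h^2>0$, and every interior edge of $B$ has nonnegative crease.

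Glue the tetrahedra over the triangles of $B$ along their lateral faces, with common apex $o$. The directions at $o$ form a disc $\Lambda$ made of spherical triangles, the *link*. Let $A$ be its area and $\theta_i$ its total angle at $i$. Put
$$y_i=\begin{cases}\theta_i-2\pi,& i\text{ interior},\\ \theta_i-\pi,& i\text{ on the boundary}.\end{cases}$$

**(S3)** $y_i\ge0$ at every interior vertex, and $A<2\pi$.

The *defect* of the state is $N=\sum_i y_i^+$, where $y^+=\max(y,0)$. A state is *terminal* if $N=0$. By Gauss–Bonnet,
$$\sum_i y_i=A-2\pi. \tag{1}$$

By (S1), the triangles at $v$ are congruent to the lateral faces over $\partial B$. So $M$ is the boundary of the union of the tetrahedra, with $v=o$. The function $q$ is the squared distance to $o$, and $\partial\Lambda$ is the circle of directions of $M$ at $v$, of length $L$. A state is therefore an exact realization of $M$ in the Euclidean cone over $\Lambda$, in place of $\mathbb R^3$.

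For an edge $ij$ of $B$, let $\varphi_{ij}$ and $\psi_{ij}$ be the angles of the triangle $oij$ at $o$ and at $i$. Let $\beta_{ij},\beta_{ij}'$ be the dihedral angles of the adjacent tetrahedra along $ij$, with $\beta'_{ij}=0$ on $\partial B$. The crease equals
$$2r_i\sin\psi_{ij}\,(\cos\beta_{ij}+\cos\beta'_{ij}).$$
It is nonnegative exactly when $\beta_{ij}+\beta'_{ij}\le\pi$. Edges at $v$ have crease zero. Hence $q$ is 2-concave on all of $M$.

**Lemma 3.** Every state has the following properties.

(a) $\Lambda$ is CAT(1), lies in a ball of radius $L/4$, and has area $A\le2\pi(1-\gamma)$.

(b) Every edge of $T$ is the unique shortest path in $M$ between its endpoints.

(c) $\lambda^3\le\sqrt q\le1$ on $B$.

(d) The two triangles at an interior edge of $B$ with zero crease form a strictly convex quadrilateral. So do the two triangles at an edge $vi$ with $y_i>0$.

(e) $\sum_j(\pi-\beta_{ij}-\beta'_{ij})\ge\lambda$ at every interior vertex $i$.

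(f) $\sin\varphi_{ij}\ge\lambda^2/4$ for every edge of $B$.

*Proof.* (a) Interior cone angles are at least $2\pi$, so $\Lambda$ is locally CAT(1). A simple closed geodesic would bound a disc of area at least $2\pi$, by Gauss–Bonnet. So $\Lambda$ is CAT(1) by (C2). Apply (C4) to $\partial\Lambda$. The majorizing map has degree one and is therefore onto. This gives the radius and area bounds. By (C1), every local geodesic in $\Lambda$ then has length at most $L/2<\pi$.

(b) The cone over $\Lambda$ is CAT(0), and $M$ embeds in it preserving lengths of paths. Each edge of $T$ is a geodesic of the cone.

(c) The upper bound follows from $\sqrt q\le d(v,\cdot)$. On an edge $ij$ of $\partial B$ we have $r_i,r_j\ge\lambda$ and $\varphi_{ij}\le L/2$, so $\sqrt q\ge\lambda\gamma$ there.

View $u=q^{-1/2}$ as a function on $\Lambda$ by radial projection of $B$. Along a geodesic avoiding the vertices, (S2) gives $u''+u\ge0$. A generic point lies on such a geodesic with both ends on $\partial\Lambda$, and its length is at most $L/2$. Comparison with a sinusoid gives $u\le\gamma^{-1}\max_{\partial\Lambda}u$. Thus $\sqrt q\ge\lambda\gamma^2\ge\lambda^3$.

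For the remaining parts, consider the space of directions of the cone at the vertex $i$. It is the spherical suspension over a circle or an interval of length $\theta_i$, so it is CAT(1). Take the direction toward $o$ as north pole. The surface $M$ traces in this space a closed polygon $\Gamma_i$ of length $2\pi-\delta_i$, whose side lengths are the angles of $T$ at $i$.

The corner of $\Gamma_i$ belonging to an interior edge $ij$ has polar distance $\psi_{ij}$ and angle $\beta_{ij}+\beta'_{ij}$. If $i$ is a boundary vertex, $\Gamma_i$ passes through the north pole with angle $\min(\theta_i,\pi)$. Any two points of $\Gamma_i$ are at distance at most $\pi-\delta_i/2$. By (C1), every locally geodesic arc of $\Gamma_i$ is shorter than $\pi$.

(d) At either end $i$ of an edge with zero crease, the two adjacent sides of $\Gamma_i$ form a local geodesic. So the quadrilateral has angle less than $\pi$ there. The same holds at $i$ for an edge $vi$ with $\theta_i>\pi$. In that case the two sides of $\partial\Lambda$ at $i$ also form a local geodesic, so the angle at $v$ is less than $\pi$.

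(e) Majorize $\Gamma_i$ by $\Omega$. The sum in (e) is at least the sum of the exterior angles of $\Omega$, which is
$$2\pi-\operatorname{area}\Omega\ge2\pi\sin(\delta_i/4)\ge\delta_i .$$

(f) We first show $\psi_{ij}\le\pi-\delta_i/2$. This is clear if $\Gamma_i$ contains the north pole. If $i$ is interior, the cotangent $f$ of the polar distance satisfies $f''+f\ge0$ as a function of longitude. Hence $f(\vartheta)+f(\vartheta+\pi)\ge0$. So two points of $\Gamma_i$ whose longitudes differ by $\pi$ have polar distances with sum at most $\pi$. This sum is then their distance, which is at most $\pi-\delta_i/2$.

If $\varphi_{ij}\ge\pi/2$, use $\varphi_{ij}\le L/2\le\pi-\lambda/2$. Otherwise one of the other two angles of $oij$, say $\psi_{ij}$, lies in $[\pi/4,\pi-\lambda/2]$. Then $\sin\varphi_{ij}=\ell_{ij}\sin\psi_{ij}/r_j\ge\lambda^2/4$. ∎

By (b), $T$ has no loops or multiple edges, and an edge is determined by its endpoints. In particular, only finitely many triangulations occur in states.

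**Lemma 4.** If $(T,r^k)$ are states and $r^k$ decreases to $r$, then $(T,r)$ is a state.

*Proof.* By Lemma 3(a), only the condition $h^2>0$ needs proof. The limit $q$ is 2-concave, and it is positive away from $v$ by Lemma 3(c). Suppose $h=0$ on a triangle of $B$, and let $x$ be an interior point of that triangle. Lemma 2(b) gives $d(v,x)^2\le q(x)\le q_{T,r^1}(x)$. But in the cone of the first state, the unique shortest path from $o$ to $x$ does not lie in $M$. So $q_{T,r^1}(x)<d(v,x)^2$, a contradiction. ∎

## 4. Lowering a set of radii

We first recall the variation formula of [4]. Keep $T$ fixed and vary the interior radii, assuming only (S1) and (S2). The spherical and plane laws of cosines give
$$d\theta_i=-\sum_j\frac{\cot\beta_{ij}+\cot\beta'_{ij}}{\sin\psi_{ij}}\,d\psi_{ij},\qquad d\psi_{ij}=\frac{dr_j-\cos\varphi_{ij}\,dr_i}{r_i\sin\varphi_{ij}} .$$
The sum is over interior edges of $B$, since the lateral faces over $\partial B$ do not change. If $\dot r=-z$, we obtain
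$$\dot y_i=\sum_j w_{ij}(z_j-z_i)+m_iz_i, \tag{2}$$
where
$$w_{ij}=w_{ji}=\frac{\ell_{ij}(\cot\beta_{ij}+\cot\beta'_{ij})}{r_ir_j\sin^2\varphi_{ij}}\ge0,\qquad m_i=\sum_jw_{ij}(1-\cos\varphi_{ij}).$$
This is the discrete counterpart of the operator $\nabla_i(C^{ij}\nabla_jz)+(\operatorname{tr}W)z$ of [11].

For $\beta+\beta'\le\pi$ we have $\cot\beta+\cot\beta'\ge2\cot\frac{\beta+\beta'}2\ge\pi-\beta-\beta'$. So in a state, Lemma 3(c),(e) give
$$m_i\ge\lambda^2/2\qquad\text{at every interior vertex.} \tag{3}$$

**Lemma 5 (exact defect recursion).** Take a state and a nonempty set $S$ that either consists of interior vertices or is a single boundary vertex. Suppose $y_i\ge g>0$ on $S$. Then there are $t^*>0$ and states with radii $r-t\mathbf 1_S$, for $0\le t\le t^*$, such that
$$y_i(t)=y_i-e_i(t)+a_i(t)\quad(i\in S),\qquad y_j(t)=y_j+e_j(t)\quad(j\notin S). \tag{4}$$
The functions $e_i,e_j,a_i$ are continuous and nondecreasing, vanish at $0$, and satisfy
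$$\sum_{i\in S}e_i=\sum_{j\notin S}e_j=:F,\qquad F(t^*)=\frac g2,\qquad \sum_{i\in S}a_i(t)=A(t)-A\ge\frac{\lambda^2t}2. \tag{5}$$
For $t>0$ all of $S$ is interior, and no other vertex changes type. The triangulation changes at $O(n^4)$ times, by $O(n^2)$ flips each time. Finally,
$$|F(t)-F(t')|\le C_\lambda|t-t'|^{1/2}. \tag{6}$$

*Proof.* **Continuing from a state.** Suppose we have a state at time $t_0$. Each crease is a polynomial in $t$ of degree at most two. If the crease of an interior edge of $B$ is negative just after $t_0$, it vanishes at $t_0$. By Lemma 3(d) the edge can be flipped. At time $t_0$ the flip changes neither $q$ nor $\Lambda$, so we still have a state.

Repeat this. Just after $t_0$ each flip raises $q$, so no edge returns. By Lemma 3(b), the process stops after $O(n^2)$ flips. Then (S2) holds just after $t_0$.

**Releasing a boundary vertex.** If $S=\{i\}$ is a boundary vertex, we make one more flip at $t=0$, after those above. Let $j,k$ be its neighbours on $\partial B$. By Lemma 3(d), we can replace $vi$ by $jk$. This adds the triangle $jik$ to $B$ and preserves (S1).

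At $t=0$ the new tetrahedron is the plane convex quadrilateral $ojik$. Shortening its diagonal $oi$ folds it along $jk$, so it is nondegenerate for small $t>0$. As $t\downarrow0$, its dihedral angles tend to $\pi$ along $oi$ and $jk$, and to $0$ along the other four edges. So the edges $ij$ and $ik$ have positive crease for small $t$. Also $A$ and all the $y$'s are continuous at $0$, since $\theta_i$ gains $\pi$ just as $i$ becomes interior.

**Between flips.** Let $t_1$ be the first root after $t_0$ of a radius, of a squared height over $B$, or of an interior crease that is not identically zero. On $(t_0,t_1)$, conditions (S1) and (S2) hold. Integrate (2) with
$$\dot e_i=\sum_{j\notin S}w_{ij},\qquad \dot e_j=\sum_{i\in S}w_{ij},\qquad \dot a_i=m_i .$$
This gives (4) and the equality of the two sums defining $F$. It also shows that $F$ is nondecreasing on all of $[t_0,t_1)$. By (1), $\sum a_i=A(t)-A$.

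While $F\le g/2$, we have $y_i\ge g/2$ on $S$, and the other $y_j$ do not decrease. The area is continuous, and by Lemma 3(a) it cannot enter the interval $(2\pi(1-\gamma),2\pi)$. So (S3) persists, and (3) gives the inequality in (5).

If $F<g/2$ throughout $[t_0,t_1)$, Lemma 4 gives a state at $t_1$. Then $t_1$ is a root of a crease, and we continue from there unless $F(t_1)=g/2$. By Lemma 3(b), a crease polynomial is determined by four vertex labels. So there are only $O(n^4)$ possible roots, and $F$ must reach $g/2$.

**Continuity.** The angle at $i$ of a triangle $ijk$ of $\Lambda$ has cosine
$$\frac{\cos\varphi_{jk}-\cos\varphi_{ij}\cos\varphi_{ik}}{\sin\varphi_{ij}\sin\varphi_{ik}} .$$
By Lemma 3(c),(f), this is $C_\lambda$-Lipschitz in $t$. Since $\arccos$ is $\frac12$-Hölder, summing over $O(n)$ angles and $O(n^4)$ intervals gives (6). ∎

## 5. The stationary estimate

The next result is a quantitative relative of Cauchy's arm lemma. It is essential that the bound is linear in $N$ and does not involve $\lambda$.

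**Proposition 6.** Consider a state and a terminal state on $M$, the second marked by stars. Suppose that every boundary vertex $i$ of the terminal state is a boundary vertex of the first, with $y_i\le y_i^*$. Then
$$A^*-A\le 3N/\gamma^2\le3n^2N .$$

*Proof.* For a boundary vertex $i$ of $\Lambda$, put $\kappa_i=\max(-y_i,0)$. Put $\kappa_i^*=-y_i^*$ if $i$ is on $\partial\Lambda^*$, and $\kappa_i^*=0$ otherwise. By hypothesis $\kappa_i\ge\kappa_i^*$. By (1),
$$A^*-A=\sum_i(\kappa_i-\kappa_i^*)-N. \tag{7}$$
Both boundaries are the circle of directions of $M$ at $v$, so they share an arc length parameter $s$.

**Polar coordinates.** Fix $0<\gamma'<\gamma$. By Lemma 3(a), we can choose a point $c$ inside a triangle of $\Lambda$ such that all of $\Lambda$ is within distance $\arccos\gamma'$ of $c$. Let $\rho(s)$ be the distance from the boundary point $s$ to $c$. Away from the vertices, let $\alpha(s)\in[0,\pi]$ be the angle from the forward tangent to the geodesic toward $c$. By (C1), $\alpha$ is continuous there.

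The geodesic from $c$ to $s$ is a broken great arc. It meets each triangle in a connected set, so it has finitely many possible combinatorial types. The boundary therefore splits into finitely many intervals on each of which the type is constant. On such an interval, let $j$ be the last vertex on the geodesic, or $j=c$ if there is none. Let $\hat\rho\le\rho$ be the distance from $j$ to $s$. Spherical trigonometry gives
$$\rho'=-\cos\alpha,\qquad\alpha'=\cot\hat\rho\,\sin\alpha,$$
and the direction in which the last segment leaves $j$ turns at speed $\sin\alpha/\sin\hat\rho$.

Where $\sin\alpha>0$, this direction determines $s$, because the segment ends transversally on the boundary. If $j$ is a vertex, the direction makes an angle at least $\pi$ with the geodesic from $j$ back to $c$. Such directions have total measure at most $y_j^+$, whether $j$ is interior or on the boundary. The directions at $c$ have measure $2\pi$.

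Define $k(s)$ by $\alpha'=\cot\rho\,\sin\alpha-k$. Then $k=0$ where $j=c$, and $|k|\le\sin\alpha/\sin\hat\rho$ elsewhere, since $\hat\rho\le\rho<\pi/2$. Therefore
$$\oint|k|\,ds\le N,\qquad \oint\frac{\sin\alpha}{\sin\rho}\,ds\le2\pi+N. \tag{8}$$

At a boundary vertex $i$, let the direction toward $c$ divide $\theta_i$ into angles $b$ and $\theta_i-b$. By the first variation formula, $\alpha$ drops there by
$$k_i=\pi-\min(b,\pi)-\min(\theta_i-b,\pi).$$
If $\theta_i\le\pi$, then $k_i=\kappa_i$. Otherwise $\kappa_i=0$ and $-y_i\le k_i\le0$. Hence
$$\sum_i|\kappa_i-k_i|\le N. \tag{9}$$

Make the same construction in $\Lambda^*$. There $k^*=0$, the drops are $\kappa_i^*$, and $\oint\sin\alpha^*/\sin\rho^*\,ds=2\pi$.

**A comparison function.** Write $\mathrm i=\sqrt{-1}$ and set
$$z=\tan(\rho/2)\,e^{\mathrm i\alpha},\qquad z^*=\tan(\rho^*/2)\,e^{\mathrm i\alpha^*},\qquad Z=z\,\overline{z^*},$$
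$$G=\alpha-\alpha^*-2\arg(1+Z),\qquad W=\operatorname{Re}\frac{1-Z}{1+Z}.$$
Since $|Z|\le(1-\gamma')/(1+\gamma')<1$, the function $G$ is single-valued and $\gamma'\le W\le1/\gamma'$.

Away from the vertices, the equations for $\rho'$ and $\alpha'$ give $z'=-\frac12(1+z^2)-\mathrm ikz$. The same holds for $z^*$ with $k^*=0$. Consequently
$$Z'=-\tfrac12\,(z+\overline{z^*})(1+Z)-\mathrm ikZ .$$
Using $\cot\rho+\tan(\rho/2)=1/\sin\rho$, we get
$$G'=\frac{\sin\alpha}{\sin\rho}-\frac{\sin\alpha^*}{\sin\rho^*}-Wk .$$

For fixed $\rho$ and $\rho^*$, the derivative of $G$ with respect to $\alpha-\alpha^*$ is $W$. So at the vertex $i$, the function $G$ drops by $W_i(k_i-\kappa_i^*)$ for some $W_i\in[\gamma',1/\gamma']$.

The total change of $G$ around the circle is zero. With (8) and (9), this gives
$$\sum_iW_i(\kappa_i-\kappa_i^*)=\oint\frac{\sin\alpha}{\sin\rho}\,ds-2\pi-\oint Wk\,ds+\sum_iW_i(\kappa_i-k_i)\le N+\frac{2N}{\gamma'} .$$
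The left side is at least $\gamma'\sum(\kappa_i-\kappa_i^*)$. Let $\gamma'\uparrow\gamma$ and use (7). ∎

## 6. The iteration

Take a state with $X=\max_iy_i>0$. By (1), some $y_j$ is negative. So the sorted numbers $y_i^+$ have a gap of at least $X/n$. A *round* consists of three steps.

1. Choose a nonempty proper subset $S\subset\{1,\dots,n\}$ and a number $g\in[X/(8n),X/(2n)]$ such that $y_i\ge y_j^++g$ for all $i\in S$ and $j\notin S$.
2. If $S$ contains a boundary vertex, replace $S$ by that vertex alone. Such a round is called a *release*.
3. Lower the radii in $S$ as in Lemma 5, to any time $t\le t^*$ with $F(t)\ge g/4$.

There are at most $n$ releases, since an interior vertex stays interior.

**Proposition 7.** From any state, every sequence of rounds reaches $N\le\xi$ within $O(n^{11/2}\log(n/\xi))$ rounds, for $0<\xi<1$. Moreover, for every state $(T,r)$ there is a terminal state $(T^*,r^*)$ with
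$$0\le r_i-r_i^*\le6n^2\lambda^{-2}N. \tag{10}$$

*Proof.* Let $E=\|y^+\|_2$, so that $X\ge E/\sqrt n$ and $N\le\sqrt n\,E$. Consider a round that is not a release, and let $\tilde y$ be the vector (4) with the terms $a_i$ omitted. Then
$$\|\tilde y^+\|_2^2\le E^2-2\sum_{i\in S}y_ie_i+2\sum_{j\notin S}y_j^+e_j+2F^2\le E^2-2F(g-F)\le E^2-\tfrac38g^2 .$$
We have $g^2\ge E^2/(64n^3)$. By (5), the omitted vector has norm at most $\Delta A$, the increase of area in the round. Hence
$$E_{\rm new}\le\Big(1-\frac1{400n^3}\Big)E+\Delta A. \tag{11}$$
In a release, (4) and (5) give
$$E_{\rm new}\le E+F+\Delta A\le\Big(1+\frac1{4n}\Big)E+\Delta A. \tag{12}$$

Continue the rounds forever, or until $N=0$. The increments $\Delta A$ have sum at most $2\pi$, so (11) forces $E\to0$. The radii decrease, and finitely many triangulations occur. By Lemma 4, a subsequence converges to a terminal state $(T^*,r^*)$.

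The areas increase to $A^*$. A boundary vertex of $T^*$ was never lowered, so its $y_i$ never decreased. Thus Proposition 6 applies to every state of the sequence, and
$$0\le A^*-A\le3n^2N .$$
By (5), the remaining step lengths $t$ sum to at most $2\lambda^{-2}(A^*-A)$. This proves (10).

Now put
$$\Phi=E+(A^*-A).$$
Then $E\le\Phi\le4n^{5/2}E$. The term $\Delta A$ cancels in the change of $\Phi$. By (11), a round that is not a release gives
$$\Phi_{\rm new}\le\Phi-\frac{E}{400n^3}\le\Big(1-\frac1{1600\,n^{11/2}}\Big)\Phi .$$
By (12), all releases together multiply $\Phi$ by at most $e^{1/4}$. Initially $\Phi=O(n)$, because $\Lambda$ has $O(n)$ triangles. The bound on the number of rounds follows. ∎

## 7. From small defect to coordinates

Given a state, lay out the triangles of $\Lambda$ on the unit sphere along a spanning tree of the dual graph. Let $u_i$ be any image of the vertex $i$. Set $x_i=r_iu_i$ and $x_v=0$.

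**Proposition 8.** A congruent copy of $P$ has vertices $p_i$ with $|x_i-p_i|\le C_\lambda N^{1/8}$.

*Proof.* **The layout.** We claim that
$$|\angle(u_i,u_j)-d_\Lambda(i,j)|=O(nN). \tag{13}$$
The holonomy of a simple dual loop is a product of conjugates of rotations through the angles $y_k$ of the enclosed vertices. So the placements of two adjacent triangles fail to match by a rotation through at most $N$.

Follow the geodesic from $i$ to $j$ by a chain of $O(n)$ adjacent triangles, passing on one side of each vertex that it meets. Unfold this chain. The geodesic becomes a broken great arc of length $d_\Lambda(i,j)<\pi$, turning by at most $y_k^+$ at a vertex $k$. The distance between its ends is therefore within $N$ of its length. The unfolding differs from the layout by $O(n)$ rotations through at most $N$ each. This proves (13).

**Terminal states.** When $N=0$, the same argument applies to any two points of $\Lambda$. It shows that the layout is an isometry onto a convex spherical polygon. By (S2), the homogeneous function on the cone over this polygon that equals $1$ on $B$ is locally convex, hence convex. So the tetrahedra form a convex polyhedron with boundary $M$. By Alexandrov's uniqueness theorem, it is $P$.

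**Comparing links.** Take the terminal state from (10). By Lemma 2(a), $|q-q^*|\le\zeta:=C_\lambda N$ on $M$. We may assume $\zeta\le\lambda^6/2$, since otherwise the proposition is trivial.

The radial projection to $\Lambda$ of a unit-speed path in $M\setminus\{v\}$ has length
$$\int\frac{\sqrt{q-\dot q^2/4}}{q}\,ds. \tag{14}$$
Lift the geodesic of $\Lambda$ from $i$ to $j$ to $B$. The lift consists of $O(n)$ straight segments of length at most $1$, on which $q,q^*\ge\lambda^6/2$.

On each segment, $\dot q$ and $\dot q^*$ are bounded by $2$. By 2-concavity they have total variation $O(1)$. Integration by parts gives $\int(\dot q-\dot q^*)^2ds=O(\zeta)$. So replacing $q$ by $q^*$ changes (14) by at most $C_\lambda\zeta^{1/4}$. Exchanging the roles of the two states, we conclude that
$$|d_\Lambda(i,j)-d_{\Lambda^*}(i,j)|\le C_\lambda N^{1/4}.$$

Place $P$ with $p_v=0$. By the last bound, (10) and (13), the Gram matrices $H$ of $(x_i)$ and $H^*$ of $(p_i)$ differ entrywise by at most $C_\lambda N^{1/4}$. The Powers–Størmer inequality gives the standard bound $\min_{O\in O(3)}\sum_i|x_i-Op_i|^2\le\|H-H^*\|_{\rm tr}$, which finishes the proof. ∎

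## 8. The initial state

Choose a shortest path from $v$ to each other vertex, and call these paths *legs*. They meet only at $v$. Cutting along them gives a flat disc $U$, the star unfolding. It has $2n$ corners, which are alternately copies of $v$ and the vertices $1,\dots,n$. We develop $U$ into the plane; we do not need the development to be injective.

The disc $U$ is CAT(0), so two corners are joined by at most one diagonal. The legs cut the given triangles into convex pieces, and a straight segment in $U$ visits each piece at most once. So all diagonals can be found in polynomial time by tracing segments. A maximal noncrossing family of diagonals triangulates $U$, and hence $M$.

**Lemma 9.** Suppose each leg is the unique shortest path between its ends. Put $r_i=d(v,i)$. Then $O(n^2)$ flips inside $U$ produce a state.

*Proof.* For any triangulation of $U$, the function $f=d(v,\cdot)^2-q$ is nonnegative by Lemma 2(a). It vanishes at the vertices and along the legs. Across an edge with negative crease, $f$ is concave with a strict kink. So no leg has negative crease.

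Let a diagonal $ij$ with adjacent triangles $ijk$ and $ijl$ have negative crease. Suppose their quadrilateral has angle at least $\pi$ at $j$. The segment from $k$ to $j$ then extends beyond $j$ within the quadrilateral. By approximation with parallel segments, $f$ is concave along it, with a strict kink at $j$. Since $f(k)=f(j)=0$, we get $f<0$ just beyond $j$, a contradiction. So the quadrilateral is strictly convex and $ij$ can be flipped.

No diagonal returns, so after $O(n^2)$ flips $q$ is 2-concave. The squared Euclidean distance from $v$ on $\partial P$ has the form $q_{T',r'}$ with $r'\le r$. By Lemma 2(a), $q\ge q_{T',r'}$, so $q>0$ away from $v$. By Lemma 2(b), $h^2\ge0$ on every triangle.

On a triangle with corner $v$, this forces $q=|x-v|^2$. So every edge at $v$ is a shortest path to another vertex, and hence a leg. This proves (S1), with no interior vertices.

Suppose $h=0$ on a triangle $\Delta$ of $B$. By Lemma 2(b) and $f\ge0$, we have $d(v,x)=|x-a|$ on $\Delta$. For some corner $k$, the line through $a$ and $k$ meets $\Delta$ in a segment. Along this segment, $d(v,\cdot)$ leaves $k$ with derivative $\pm1$.

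By uniqueness of the leg, this derivative is $-\cos\chi$, where $\chi$ is the angle between the segment and the leg. We have $\chi>0$ because the leg does not lie in $\Delta$. We have $\chi<\pi$ because $\delta_k>0$. This contradiction proves (S2).

Finally, $\Lambda$ consists of spherical triangles glued along sides in the pattern of a tree. It is CAT(1) by (C3). Applying (C4) as in Lemma 3(a) gives $A<2\pi$. ∎

Ties between shortest paths are removed as follows. Move each corner $i$ of $U$ outward along the bisector of its angle, by $\eta$ times the distance between the two adjacent copies of $v$. Keep the copies of $v$ fixed. Paired sides still have equal length. For small $\eta>0$, regluing gives a sphere $M_\eta$ with positive curvatures. The coordinates of its corners are linear in $\eta$, with rational coefficients if those of $U$ are rational.

**Lemma 10.** For all small $\eta>0$, each leg is the unique shortest path between its ends in $M_\eta$.

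*Proof.* As $\eta\to0$, shortest paths from $v$ to $i$ subconverge to a shortest path of $M$. The limit is the leg or a diagonal of $U$ ending at $i$. So for small $\eta$, every shortest path is the perturbation of such a side or diagonal.

Per unit displacement of $i$, its length has derivative $\cos\chi$, where $\chi$ is its angle with the inner bisector at $i$. For the leg, $\chi=\pi-\delta_i/2$. For a diagonal, $\chi$ is strictly smaller. So the leg becomes strictly shorter than every diagonal that tied with it. ∎

## 9. Proof of Theorem 1

### Preprocessing

The diameter of $M$ is at most $m$ times the longest side. The distance between two vertices is at least the smallest altitude. So we can scale by a power of two to get $\operatorname{diam}M\le1/2$, and take
$$\log(1/\lambda)=O\big(\log m+\log R+\log(2\pi/\delta)\big).$$
In case (b), $e^{\mathrm i\delta_i}\ne1$ is a product of rational gluing rotations. Hence $\log(1/\lambda)$ is polynomial in the input length.

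Let $v$ be a vertex of largest curvature. In case (b) the legs are given. In case (a) we use two results on the real RAM.

- Dubois [8, Theorem 1.1] computes the intrinsic Delaunay tessellation of $M$ in time $O(m^3\log^2m\,\log^4R)$.
- Löffler, Ophelders, Silveira and Staals [12] show that a shortest path visits each Delaunay triangle $O(1)$ times. On such a triangulation they compute shortest paths from a given source in polynomial time.

In both cases we obtain $U$ and a triangulation of it in polynomial time. Assume for now that the legs are unique shortest paths.

### The algorithm

Build the state of Lemma 9. Perform rounds until $N\le\xi$, and output the points of §7. By Proposition 8 and $\operatorname{diam}M\ge\lambda$, we may take $\log(1/\xi)=O(\log(1/\lambda)+\log(1/\varepsilon))$. By Proposition 7, the number of rounds is polynomial. It remains to implement a round.

We store $T$, its squared edge lengths, the areas of its triangles, and the numbers $d(v,i)-r_i$. These last numbers will be dyadic. A flip updates the squared lengths and areas by rational formulas.

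We need three kinds of test:

- comparing the roots $t_1$ of Lemma 5 with each other and with dyadic numbers;
- finding the sign of a crease just after such a root;
- comparing a radius, or the cosine of an angle, with a dyadic number.

Each is a first-order statement of bounded size about boundedly many stored or dyadic numbers. By quantifier elimination, it takes $O(1)$ field operations and sign tests. By bisection, radii and angles can then be approximated in time polynomial in the number of digits.

Approximating $y$ lets us either stop with $N\le\xi$ or certify $N\ge\xi/2$. In the second case $X\ge\xi/(2n)$. Knowing $y$ to within $X/(100n)$ then suffices to choose $S$ and a power of two $g$ in step 1.

For step 3, use (6) to choose a dyadic grid spacing $\tau\ge g^2/C_\lambda$ such that $F$ changes by at most $g/100$ over any interval of length $\tau$ in $[0,t^*]$. Evaluate $F$ to within $g/100$. Call a grid point *high* if the computed value is at least $g/3$.

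Go through the intervals $[t_0,t_1)$ of Lemma 5 in order. Recall that $F$ is defined and nondecreasing on the whole current interval.

- If the last grid point before $t_1$ is not high, then $t_1<t^*$ by the choice of $\tau$. Perform the flips at $t_1$ and continue.
- Otherwise, binary search finds a high grid point $t$ in the interval whose predecessor is not high. By the choice of $\tau$, we have $t<t^*$ and $g/4\le F(t)\le g/2$.

There are $O(n^4)$ intervals, so a round takes polynomially many operations. All step lengths are dyadic with $O(\log(1/\xi))$ bits. The final layout composes $O(n)$ rotations, so it can be computed from approximate angles.

### Ties and the size of the numbers

In general, run the algorithm on $M_\eta$, with $\lambda/2$ in place of $\lambda$ and with $\eta$ a positive infinitesimal. That is, compute in the ordered field $\mathbb R(\eta)$ in case (a) and $\mathbb Q(\eta)$ in case (b). This is possible because the algorithm uses only field operations and sign tests.

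During Lemma 9, the stored lengths and areas come directly from the corners of $U$. Afterwards every edge is a unique shortest path, by Lemma 3(b), so it crosses each leg at most once. Every triangle can therefore be unfolded from the corners of $U$ using $O(n)$ gluing maps.

It follows that each stored squared length or area, in lowest terms, is a rational function of $\eta$ of degree $O(n)$. In case (b) its coefficients have polynomially many bits. These bounds do not depend on the number of rounds. So every field operation and sign test takes polynomial time in the stated model.

The output consists of dyadic numbers determined by finitely many sign tests. It is therefore also the output of a valid run on $M_\eta$ for every sufficiently small real $\eta>0$. By Lemma 10 and Proposition 8, it approximates the vertices of the polyhedron $P_\eta$ of $M_\eta$, with an error bound independent of $\eta$.

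As $\eta\to0$, the vertices of $P_\eta$ converge to those of $P$, up to isometries. Indeed, any subsequential limit is a convex polyhedron, possibly flat, with boundary metric $M$ [1, Ch. 4], and $P$ is unique. So the same error bound holds for $P$. This proves Theorem 1. ∎
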